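\documentclass[twocolumn]{article}
\usepackage[textwidth=17.6cm,textheight=22cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}_2}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
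\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}

\title{A Higher Spin-Statistics Theorem for Invertible Lattice Systems at the Prime Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\twocolumn[
\begin{@twocolumnfalse}
\maketitle
\begin{abstract}
\noindent We prove that invertible states of quantum spin systems obey the $2$-primary part of the higher spin-statistics theorem, in every dimension and without assuming a continuum limit. Under stacking these states form a spectrum. We show that after localization at $2$ it splits into Eilenberg--Mac\,Lane spectra, and that the higher statistics action of the stable orthogonal group reduces to complex conjugation. As a consequence we obtain, in every spatial dimension $d$, an index for symmetry-protected phases with values in the $2$-primary part of $H^{d+1}(\Gamma;U(1))$. For every finite $2$-group $\Gamma$ it separates all group cohomology states.
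\end{abstract}
\vspace{1em}
\end{@twocolumnfalse}
]

\section{Introduction}

A lattice of spins is made of bosons, but its ground state can support excitations with other statistics. The \emph{invertible} states, those that can be disentangled after stacking with a second state, have no such excitations. They do have statistics of their own, because identical layers in a stack can be permuted. Mathematically, stacking makes the space of invertible states the infinite loop space of a spectrum $E$, and a phase is a map $\Sph\to E$ from the sphere spectrum. Its value on $\pi_1(\Sph)=\Z/2$ records the exchange of two layers. Its values on $\pi_3(\Sph)=\Z/24$ and on the higher stable stems are \emph{higher statistics}.

For unitary invertible quantum field theories, Krulewski, M\"uller and Stehouwer~\cite{KMS} showed that higher statistics is governed by geometry. The action of the stable orthogonal group $\Or$ through the $J$-homomorphism matches a \emph{higher spin} action on spacetimes, which for oriented spacetimes is just orientation reversal. Now it is conjectured that the invertible phases of spin systems in $d$ spatial dimensions are classified by oriented invertible field theories, that is, by the spectrum $\Sigma^{d+2}I_\Z MSO$~\cite{Kitaev,Kapustin,FH}. This makes two predictions about $E$. First, the higher statistics action should factor through $\det\colon\Or\to\Or_1$. Second, by Wall's theorem on $MSO$~\cite{Wall}, all $k$-invariants of $E$ should vanish at the prime $2$.

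The argument of~\cite{KMS} does not apply to a lattice state, which has no rotation symmetry and is not given as a reflection positive field theory. Rigorous results have been concentrated in low dimensions. Spectra of invertible phases were constructed by Kubota~\cite{Kubota} and by Jones, Sopenko and Thorngren~\cite{JST}. For $d=2$, Sopenko~\cite{SopenkoRP} found reflection positive representatives, proved that complex conjugation inverts phases, and used permutations of layers to define an index. Group cohomology indices for general symmetry-protected states are known for $d\le2$~\cite{Ogata,SopenkoSPT}. To define them for all $d$ one has to control $k$-invariants that start from the unknown groups of higher-dimensional phases.

In this paper we prove both predictions at the prime $2$, for spin systems on an arbitrary compact subset of Euclidean space (Theorem~\ref{thm:main}).\footnote{We work with sequences of finite systems. Exponential and superpolynomial tails are allowed, and no translation invariance or commuting projector structure is assumed.} The proof needs no knowledge of the groups of phases. We then deduce that families of invertible states have a higher Berry class with $2$-adic integer coefficients (Theorem~\ref{thm:index}), and that the states of Chen, Gu, Liu and Wen~\cite{CGLW} are distinguished by the $2$-primary parts of their cocycles in all dimensions (Corollary~\ref{cor:spt}). The splitting is expected to be false at odd primes. The first prediction should hold there too, but we do not prove this.

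Here is the idea. A mixed state $\rho$ has a canonical purification, the vector $\sqrt\rho$, which for a pure state $\psi$ is $\psi\otimes\overline\psi$. One would like to contract the map $\psi\mapsto\psi\otimes\overline\psi$ by gradually erasing $\psi$. Done naively this fails, since the canonical purification of a partly erased state can have long-range correlations~\cite[Section~1.1]{SopenkoRP}. We repair it by cutting random notches into the boundary of the erased region, indexed by the digits of a binary counter. Each step of the erasure can then be undone locally at the price of advancing the counter by one, which hardly changes its distribution. The resulting contraction respects two commuting involutions. This trivializes the higher statistics action on the subgroup $\Z/2\times\Z/2\subset SO_3$, and a calculation in the Steenrod algebra shows that this small subgroup forces the whole $2$-primary statement.

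Several ingredients come from earlier work. The use of canonical purification for invertible phases is due to Sopenko~\cite{SopenkoRP}. Locally reversible channels were introduced as an equivalence relation in~\cite{Sang}, and their lifts to canonical purifications are studied in~\cite{HSWZ}. Our resettable states are close in spirit to the extendible states of~\cite{KKR}. The pump in Section~\ref{sec:index} is Kitaev's~\cite{Kitaev,Kubota}.

\section{Setup}

\subsection{Invertible lattice states}

Fix a nonempty compact set $K\subset\R^D$, for example a sphere or a torus. Distances are measured in the maximum norm, and $X^r$ is the set of points of $K$ within distance $r$ of some point of $X\subset K$.

All objects below are sequences indexed by a system size $L\in\mathbb N$, and sequences that agree for large $L$ are identified. A quantity is
\begin{itemize}
\item \emph{polynomial} if it is $O(L^C)$ for some $C$,
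\item \emph{small} if it is $O(L^{-c})$ for some $c>0$,
\item \emph{negligible} if it is $O(L^{-k})$ for all $k$.
\end{itemize}
When parameters are present, these bounds are required to be uniform in them. We write $\approx$ for equality up to a negligible error, in trace norm for states and in Hilbert space norm for vectors.

Let $Q$ be a countably infinite set, and place qubits labeled by $Q$ at every point of $K$. A \emph{state} is a density matrix on polynomially many of these qubits, all others being in the state $\ket0$. We also write $\ket0$ for the product state, and $\cA(X)$ for the algebra of operators on the qubits in $X$. A \emph{circuit} acts on polynomially many qubits and is a product of polynomially many layers, each consisting of unitary gates with disjoint supports. Its \emph{range} is the sum over the layers of the largest diameter of a gate. A circuit of range $r$ conjugates $\cA(X)$ into $\cA(X^r)$.

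\begin{definition}
A pure state $\psi$ is \emph{invertible} with range $r$ if $r$ is small and $\psi\otimes\psi'\approx U\ket0$ for a pure state $\psi'$ on further qubits and a circuit $U$ of range $r$.
\end{definition}

A \emph{family} of states over a finite simplicial complex $T$ is a map $t\mapsto\rho_t$ to the states on a common set of qubits, such that $\sqrt{\rho_t}$ is Lipschitz in Hilbert--Schmidt norm with a polynomial constant. A \emph{family of circuits} has a fixed layout and gates that are Lipschitz in operator norm with a polynomial constant.

\begin{definition}
The \emph{space of invertible states} $\cF(K)$ is the simplicial set whose $n$-simplices are the families of invertible states over $\Delta^n$.
\end{definition}

We do not ask $\psi'$ or $U$ to depend continuously on $t$. Horns are Lipschitz retracts of simplices, so $\cF(K)$ is a Kan complex, and $[T,\cF(K)]$ is the set of families over $T$ modulo families over $T\times[0,1]$. Families at negligible distance are homotopic along geodesics.

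\begin{remark}
The usual invertible states give examples. Suppose that $\psi\otimes\psi'$ on $\Z^d$, with bounded site dimensions, arises from a product state by a finite time evolution with superpolynomially decaying interactions~\cite{KSY}. Restrict $\psi$ to a cube of side $L$, collapse the boundary of the cube to a point $\infty\in S^d$, and put a purification at $\infty$. By Lieb--Robinson bounds the evolution in the cube is a circuit of small range up to a negligible error; see~\cite{HHKL}. It prepares the correct state away from $\infty$, and Uhlmann's theorem supplies one more gate near $\infty$. This gives a point of $\cF(S^d)$. We will not use this remark in the proofs.
\end{remark}

\subsection{Stacking and higher statistics}
\label{sec:stacking}

The \emph{support} of a simplex of $\cF(K)$ is the set of qubits that are not identically in the state $\ket0$. Tuples of simplices with disjoint supports form a Segal $\Gamma$-space under tensor product~\cite{Segal}. Any polynomial set of qubits can be moved continuously to unused qubits at the same points by the gates $e^{i\theta\,\mathrm{swap}}$, and these gates fix the state $\ket{00}$. Hence this $\Gamma$-space is special, and every injection of label sets $Q\to Q'$ induces an equivalence. It is grouplike, because $\psi'$ is an inverse of $\psi$. We obtain a connective spectrum
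\[
E=E(K),\qquad \Omega^\infty E\simeq\cF(K).
\]

All group actions on spectra are Borel actions, that is, functors from a classifying space to spectra. Following~\cite{KMS}, the \emph{higher statistics action} $\ominus J_E$ of $\Or$ on $E$ is the functor
\[
V\longmapsto S^{-V}\wedge E
\]
on the space $B\Or$ of virtual vector spaces of dimension zero.

Complex conjugation in the standard basis is an involution of the $\Gamma$-space. We write $E_c$ for $E$ with this action of $\Or_1=\Z/2$. It is the lattice counterpart of orientation reversal, so the counterpart of the higher spin action on oriented spacetimes is $\det^*E_c$.

\subsection{Canonical purification}
\label{sec:purification}

The \emph{canonical purification} of a state $\rho$ is the unit vector
\[
P(\rho)=\sum_{x,y}(\sqrt\rho)_{xy}\ket x\ket y
\]
on two copies of each qubit, with label set $Q\times\{1,2\}$. The map $P$ respects tensor products and $\ket0$. It sends a pure state $\psi$ to $\psi\otimes\overline\psi$, and
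\begin{equation}\label{eq:sym}
\mathrm{swap}\,P(\rho)=P(\overline\rho)=\overline{P(\rho)},
\end{equation}
where the swap exchanges the two copies.

We use the following standard facts; for the first three see~\cite{NC}.
\begin{enumerate}
\item[(Q1)] States on $n$ qubits at distance $\varepsilon\le1/e$ have entropies differing by at most $\varepsilon(n\log2-\log\varepsilon)$.
\item[(Q2)] A channel on $B$ does not increase the mutual information $I(B:C)$.
\item[(Q3)] Two unit vectors on $BC$ whose marginals on $C$ are at distance $\varepsilon$ are at distance at most $\sqrt\varepsilon$ after a unitary on $B$.
\item[(Q4)] $\bigl\||A|-|B|\bigr\|_2\le\sqrt2\,\|A-B\|_2$ for matrices $A,B$~\cite{AY}.
\end{enumerate}
Applied to $P(\rho_t)$, viewed as a matrix across a bipartition, (Q4) shows that a partial trace multiplies the Lipschitz constant of a family by at most $\sqrt2$.

\section{Proof of the higher spin-statistics theorem}

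We can now state the main result.

\begin{theorem}\label{thm:main}
Let $E=E(K)$ for a nonempty compact $K\subset\R^D$.
\begin{enumerate}
\item The localization $E_{(2)}$ is a product of Eilenberg--Mac\,Lane spectra.
\item On $E_{(2)}$, the higher statistics action $\ominus J$ is equivalent to the action $\det^*E_c$ of $\Or$ by complex conjugation. On the subgroup $\Or_1$ this holds without localization.
\end{enumerate}
\end{theorem}

We first construct a contractible space of mixed states that contains $\cF(K)$ and is sent back to $\cF(K)$ by canonical purification. The rest of the proof is stable homotopy theory.

\subsection{Resettable states}

We write $\cG^*$ for the action of a channel $\cG$ on operators. To \emph{erase} a qubit means to replace it by $\ket0$.

\begin{definition}
A state $\rho$ is \emph{resettable} with range $r$ if $r$ is small and for every $X\subset K$ there is a channel $\cG_X$, acting only on the qubits in $X^r$, such that $\cG_X\rho\approx\rho$ and
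\begin{equation}\label{eq:causal}
\cG_X^*\bigl(\cA(Y)\bigr)\subset\cA(Y^r\setminus X)\quad\text{for all }Y\subset K.
\end{equation}
\end{definition}

Thus $\cG_X$ ignores its input on $X$, transmits information only over short distances, and nevertheless preserves $\rho$. Families of resettable states form a Kan complex $\cM(K)$, and a special $\Gamma$-space as in Section~\ref{sec:stacking}.

Call a channel $\cE$ on a region $B$ \emph{reversible on $\rho$} if $\cR\cE\rho\approx\rho$ for some channel $\cR$ on $B$.

\begin{lemma}\label{lem:reset}
Tensor products and tensor factors of resettable states are resettable. Product states and invertible states are resettable. If $\rho$ is resettable and the channels $\cE_j$ are reversible on $\rho$, on disjoint regions $B_j$ of small diameter, then $(\prod_j\cE_j)\rho$ is resettable.
\end{lemma}

\begin{proof}
For tensor products, take the tensor product of the channels. For a factor $\rho$ of $\rho\otimes\rho'$, adjoin $\rho'$, apply $\cG_X$, and discard the added qubits. For a product state, prepare the qubits in $X$ afresh. For $U\ket0$ with $U$ of range $r$, apply $U^*$, erase $X^r$, and apply $U$; this has range $2r$. Since negligible changes of the state are harmless, the invertible case follows.

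For the last claim let $\ell$ bound the diameters, and let $J$ be the set of $j$ for which $B_j$ meets $X^{\ell+r}$. Write $\cE_J$ and $\cR_J$ for the products over $J$, and use the channel $\cE_J\,\cG_{X^\ell}\,\cR_J$. It satisfies~\eqref{eq:causal} with range $r+2\ell$ and commutes with $\cE_j$ for $j\notin J$. It preserves the new state because $\cR_J\cE_J\rho\approx\rho$, as one sees by adding polynomially many negligible errors.
\end{proof}

\subsection{Reversible erasure}
\label{sec:erasure}

Let $\rho$ be resettable with range $r$. Enlarging $r$, we assume $r=L^{-c}$. Put
\[
m=5^D,\quad n=\lceil\log^2L\rceil,\quad w=(m+1)r,\quad \ell=2nw.
\]
Then $\ell$ is small and $2^{-n}$ is negligible. A \emph{center} is a point $b\in\ell\Z^D$ within distance $\ell$ of $K$. Around each center we place a bump and $n$ concentric notches,
\begin{align*}
g_b(x)&=\max\bigl(0,1-|x-b|/\ell\bigr),\\
h_{b,j}(x)&=\max\bigl(0,1-\bigl||x-b|-R_j\bigr|/w\bigr),
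\end{align*}
where $R_j=\ell+(2j-1)w$ for $1\le j\le n$. These $n+1$ functions are nonzero on disjoint subsets of the ball $|x-b|<2\ell$.

To each center we attach a classical \emph{switch} $a_b\in\{0,1\}$ and a classical \emph{counter} $k_b=\sum_{j=1}^nk_{b,j}2^{j-1}$ with digits $k_{b,j}\in\{0,1\}$. They are stored in new qubits at a point of $K$ within distance $\ell$ of $b$. For a set $S$ of centers define
\[
f_{S,a,k}=m+1-2(m+1)\sum_{b\in S}a_bg_b-\sum_{b,j}k_{b,j}h_{b,j}.
\]
At most $m$ centers contribute near any point, and for $n\ge m+1$ each contributes a $1/w$-Lipschitz function. So $f_{S,a,k}$ is $m/w$-Lipschitz. It is positive everywhere if $S$ is empty or all switches are off. It is nonpositive on $K$ if $S$ contains all centers and all switches are on, since every point of $K$ has $g_b\ge1/2$ for some $b$.

Let the counters be uniformly distributed, and let each switch be on with probability $\sin^2\theta$, all independently. Call this classical product state $\tau_\theta$. Write $\rho[f]$ for $\rho$ with the qubits in $\{f\le0\}$ erased, and set
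\begin{equation}\label{eq:rhoS}
\rho_S=\sum_{a,k}\tau_\theta(a,k)\,\ket{a,k}\bra{a,k}\otimes\rho[f_{S,a,k}].
\end{equation}
In particular $\rho_\emptyset=\tau_\theta\otimes\rho$. For $b\notin S$ we have $\rho_{S\cup b}=\cE_b\rho_S$, where $\cE_b$ reads the switches and counters of the centers within distance $4\ell$ of $b$, and erases the qubits of the original system with $|x-b|<\ell$ and $f_{S\cup b,a,k}(x)\le0$.

\begin{lemma}\label{lem:counter}
As a channel on the ball of radius $5\ell$ around $b$, $\cE_b$ is reversible on $\rho_S$, uniformly in $S$, $b$ and $\theta$.
\end{lemma}

\begin{proof}
The recovery channel reads the same switches and counters. If $k_b=2^n-1$ it does nothing. Otherwise let $k'$ be $k$ with $k_b$ increased by one, and let $j$ be the position of the lowest zero digit of $k_b$. Put
\[
f=f_{S\cup b,a,k},\qquad f'=f_{S,a,k'}.
\]
Passing from $k$ to $k'$ switches on notch $j$ and otherwise changes only notches inside it. The bump $g_b$ also lies inside it. Hence
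\begin{equation}\label{eq:notch}
f'=f-h_{b,j}\quad\text{on }\{|x-b|\ge R_j-w\}.
\end{equation}
Let $X=\{x\in K:|x-b|\le R_j\}$. On the original system, the recovery channel applies $\cG_X$ and then erases the qubits with $|x-b|<2\ell$ and $f'(x)\le0$. Finally it replaces $k$ by $k'$. Note that $X^r$ lies in the ball $|x-b|<2\ell$.

Put $W=\{f>0\}$ and $W'=\{f'>0\}$. We claim that
\[
\cG_X^*\bigl(\cA(W')\bigr)\subset\cA(W).
\]
The qubits in $W'\setminus X^r$ are untouched by $\cG_X$ and lie in $W$ by~\eqref{eq:notch}. By~\eqref{eq:causal} it remains to show that $y\in W$ whenever $y\notin X$ is within distance $r$ of some $x\in W'\cap X^r$. In that case $|x-b|$ is within $r$ of $R_j$, so
\[
f(y)\ge f'(x)+h_{b,j}(x)-\frac{mr}w>1-\frac{(m+1)r}w=0.
\]
This proves the claim.

Since $\rho[f]$ and $\rho$ agree on $\cA(W)$, the states $\cG_X(\rho[f])$ and $\cG_X\rho\approx\rho$ agree on $\cA(W')$. Outside the ball of radius $2\ell$ we have $f=f'$. So the recovery channel turns $\rho[f]$ into $\rho[f']$ up to a negligible error. The counter is uniform, so summing over $(a,k)$ gives $\rho_S$ with an additional error of at most $2^{1-n}$.
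\end{proof}

\begin{proposition}\label{prop:contractible}
The space $\cM(K)$ is contractible.
\end{proposition}

\begin{proof}
Let $\rho_t$ be a family over a finite complex. Apply~\eqref{eq:rhoS} with $S$ the set of all centers and $0\le\theta\le\pi/2$. By (Q4) and the block diagonal form of~\eqref{eq:rhoS}, this is a family in $(t,\theta)$.

Sort the centers into the $11^D$ classes modulo $11\ell\Z^D$. Within a class the balls of radius $5\ell$ are disjoint. Adding one class at a time to $S$, Lemmas~\ref{lem:reset} and~\ref{lem:counter} show that the family consists of resettable states. It runs from $\tau_0\otimes\rho_t$ to $\tau_{\pi/2}\otimes\ket0\bra0$. The product states $\tau_0$ and $\tau_{\pi/2}$ are joined to $\ket0$ through product states. So every finite family is homotopic to the constant family $\ket0$.
\end{proof}

\subsection{Purifying the erasure}

The next lemma is the quantitative form that we need of the principle studied in~\cite{HSWZ}. Its proof uses the interpolation argument of~\cite{JRSWW}.

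\begin{lemma}\label{lem:lift}
If a channel $\cE$ on $B$ is reversible on $\rho$, then $P(\cE\rho)\approx uP(\rho)$ for a unitary $u$ on the two copies of $B$.
\end{lemma}

\begin{proof}
Let $C$ be the complement of $B$. Dilate $\cE$ to an isometry from $B$ to $AB$, where $A$ has at most twice as many qubits as $B$, and let $\sigma$ be the resulting state on $ABC$. Then $\sigma_{BC}=\cE\rho$, and $P(\sigma)$ and $P(\rho)$ have the same marginal on the two copies of $C$. By (Q2),
\[
I:=I(A:C|B)_\sigma\le I(B:C)_\rho-I(B:C)_{\cR\cE\rho},
\]
which is negligible by (Q1). Let $N$ be the number of qubits in $ABC$. By (Q3) it is enough to show that, for $I\le1$, the marginals of $P(\sigma)$ and $P(\sigma_{BC})$ on the two copies of $C$ are at distance $O(I^{1/4}+NI^{1/2})$. By continuity we may assume that $\sigma$ has full rank.

The function
\[
F(z)=\Tr\bigl(\sigma^{1-z}\sigma_{BC}^z\sigma_B^{-z}\sigma_{AB}^z\bigr)
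\]
is holomorphic and bounded on the strip $0\le\operatorname{Re}z\le\frac12$. It has $F(0)=1$ and $F'(0)=-I$, and $|F|\le1$ on the imaginary axis. For $z=\frac12+it$, the map
\[
V_t(y)=y\,\sigma_B^{-z}\sigma_{AB}^z
\]
is a Hilbert--Schmidt isometry from operators on $BC$ to operators on $ABC$, because $\Tr_A\sigma_{AB}=\sigma_B$. It acts trivially on both copies of $C$. Moreover $F(z)=\langle\sigma^z,V_t(\sigma_{BC}^z)\rangle$ is an inner product of unit vectors.

So $q=1-\operatorname{Re}F$ is nonnegative on the boundary of the strip, and the Poisson formula gives
\[
q(x)\ge\int_\R\frac{\sin2\pi x}{\cosh2\pi t+\cos2\pi x}\,q(\tfrac12+it)\,dt
\]
for $0<x<\frac12$. Dividing by $x$ and letting $x\to0$, we get
\[
I\ge\int_\R\frac{2\pi}{\cosh2\pi t+1}\,q(\tfrac12+it)\,dt.
\]
Hence there is a $t$ with $|t|\le I^{1/2}$ and
\[
\|\sigma^z-V_t(\sigma_{BC}^z)\|_2^2=2q(z)=O(I^{1/2}).
\]
Finally,
\[
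\|\sigma^z-\sigma^{1/2}\|_2\le|t|\,(\Tr\sigma\log^2\sigma)^{1/2}=O(N|t|),
\]
and likewise for $\sigma_{BC}$. Thus $P(\sigma)$ is within $O(I^{1/4}+NI^{1/2})$ of $V_tP(\sigma_{BC})$, as required.
\end{proof}

\begin{proposition}\label{prop:purify}
If $\rho$ is resettable, then $P(\rho)\approx U\ket0$ for a circuit $U$ of small range. In particular, $P$ maps $\cM(K)$ to $\cF(K)$, and a pure state is invertible if and only if it is resettable.
\end{proposition}

\begin{proof}
Take $\theta=\pi/2$ and add the centers to $S$ one at a time, class by class. By Lemmas~\ref{lem:counter} and~\ref{lem:lift}, each step changes $P(\rho_S)$ by a gate within distance $5\ell$ of the new center, up to a negligible error. These gates form $11^D$ layers, which take $P(\tau_{\pi/2})\otimes P(\rho)$ to $P(\tau_{\pi/2})\otimes\ket0$. The state $P(\tau_{\pi/2})$ is prepared by gates of diameter zero.
\end{proof}

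The same argument shows that every $P(\rho_S)$ is prepared by a circuit of range $O(\ell)$, uniformly in $S$.

\subsection{Two commuting involutions}

Let $G=\Z/2\times\Z/2$ with generators $a$ and $b$. Let $\alpha$ be the real character with $\alpha(a)=-1$ and $\alpha(b)=1$, and define $\beta$ in the opposite way. Write $E_a$ for $E$ with $a$ acting by conjugation and $b$ trivially, and similarly $E_b$. An undecorated $E$ has the trivial action, and $\epsilon$ denotes the sign representation of $\Z/2$.

\begin{proposition}\label{prop:klein}
There are equivariant equivalences
\begin{gather}
S^{\epsilon-1}\wedge E\simeq E_c\simeq S^{1-\epsilon}\wedge E,\label{eq:crt}\\
S^{\alpha+\beta+\alpha\beta-3}\wedge E\simeq E.\label{eq:klein}
\end{gather}
\end{proposition}

\begin{proof}
Let $M$ be the spectrum of $\cM(K)$, and let $E'$ be the spectrum $E$ formed with the label set $Q\times\{1,2\}$. Lemma~\ref{lem:reset} and Proposition~\ref{prop:purify} give a strictly commutative square of $\Gamma$-spaces, and hence of spectra,
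\[
\begin{tikzcd}[column sep=huge]
E\ar[r,"{\psi\mapsto(\psi,\overline\psi)}"]\ar[d]&E\times E\ar[d,"\otimes"]\\
M\ar[r,"P"]&E'.
\end{tikzcd}
\]
On the left column let $a$ act by conjugation and $b$ trivially. On the right column let $a$ act by the swap, and $b$ by the swap composed with conjugation. By~\eqref{eq:sym} the square is $G$-equivariant.

The inclusions of $Q\times\{1,2\}$ and $Q\times\{0\}$ into $Q\times\{0,1,2\}$ give an equivariant equivalence $E'\simeq E_b$. The spectrum $E\times E\simeq E\vee E$ is induced from the subgroup $\langle ab\rangle$, and $\otimes$ is an equivalence on each summand. So the right vertical map is equivalent to the projection
\[
(G/\langle ab\rangle)_+\wedge E_b\longrightarrow E_b,
\]
whose fiber is $S^{\alpha\beta-1}\wedge E_b$.

By Proposition~\ref{prop:contractible}, $M$ is contractible. Therefore conjugation is $-1$ on $\pi_*E$, and the square is homotopy cartesian. We conclude that
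\begin{equation}\label{eq:norm}
E_a\simeq S^{\alpha\beta-1}\wedge E_b.
\end{equation}
Restriction to $\langle a\rangle$ and to $\langle b\rangle$ gives the two equivalences in~\eqref{eq:crt}. Pulling these back to $G$ gives $E_a\simeq S^{1-\alpha}\wedge E$ and $E_b\simeq S^{\beta-1}\wedge E$. Substituting them into~\eqref{eq:norm} gives~\eqref{eq:klein}.
\end{proof}

\subsection{The splitting}

Let $X$ be the Thom spectrum of $\alpha+\beta+\alpha\beta-3$ over $BG$. This virtual bundle is orientable. So $X$ has a Thom class $X\to H\Z$, and the cofiber $X/\Sph$ of the bottom cell is $0$-connected. Let $R$ be the free associative ring spectrum on $X$ with unit $\Sph\to X$. Its James filtration has quotients $(X/\Sph)^{\wedge k}$, so $R$ is connective and of finite type. The Thom class extends to a ring map $R\to H\Z$.

The following lemma is a variant of the classical splitting arguments for cobordism spectra~\cite{Wall,BLP}.

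\begin{lemma}\label{lem:steenrod}
The unit $\Sph\to R_{(2)}$ extends over $H\Z_{(2)}$.
\end{lemma}

\begin{proof}
Write $H_*$ for homology modulo $2$ and $A_*=\mathbb F_2[\xi_1,\xi_2,\dots]$ for the dual Steenrod algebra, with $|\xi_i|=2^i-1$. The subalgebra $B=H_*H\Z$ is polynomial on generators of degrees $2$ and $2^i-1$ for $i\ge2$.

The image of $H_*X$ in $A_*$ is spanned by the coefficients of
\[
\varphi(x)\varphi(y)\varphi(x+y),\qquad\varphi(x)=1+\sum_{i\ge1}\xi_ix^{2^i-1}.
\]
The coefficient of $xy$ is $\xi_1^2$. For $i\ge2$, the coefficient of $x^{2^i-2}y$ is $\xi_i$ plus a polynomial in $\xi_1,\dots,\xi_{i-1}$. These elements are algebraically independent, so by counting dimensions they generate $B$. Thus $H_*R\to B$ is onto.

Let $I$ be its kernel, which lies in positive degrees. Each $N=I^k/I^{k+1}$ is a $B$-module in $A_*$-comodules. Since $H\Z\wedge\Sph/2\simeq H\mathbb F_2$, we have
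\[
H_*(\Sph/2)\otimes N\cong A_*\otimes_BN.
\]
This is a Hopf module over $A_*$, hence a cofree comodule. The filtration by the $I^k$ is finite in each degree, so the cohomology of $R/2$ is free over the Steenrod algebra. It follows that $R/2$ is a wedge of suspensions of $H\mathbb F_2$, and its mod $2$ Hurewicz map is injective. As $\Sph/2$ is self-dual up to a shift, every map $\Sigma^k\Sph/2\to R_{(2)}$ that vanishes on $H_*$ is null.

For $k>0$ the group $H_k(H\Z;\Z_{(2)})$ is finite and killed by $2$~\cite{Cartan}. So a homology decomposition builds $H\Z_{(2)}$ from $\Sph_{(2)}$ by coning off suspensions of $\Sph/2$ along maps that vanish on $H_*$. By the previous paragraph the unit extends over each stage.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The equivalence~\eqref{eq:klein} is adjoint to a map
\[
X\wedge E=(S^{\alpha+\beta+\alpha\beta-3}\wedge E)_{hG}\longrightarrow E
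\]
that restricts to a self-equivalence of $E$ on the bottom cell. Composing with the inverse of that equivalence, we get a unital map $X\to\operatorname{End}(E)$. Hence $E$ is an $R$-module. By Lemma~\ref{lem:steenrod} the identity of $E_{(2)}$ factors as
\[
E_{(2)}\to H\Z\wedge E_{(2)}\to R\wedge E_{(2)}\to E_{(2)}.
\]
So $E_{(2)}$ is a retract of a product of Eilenberg--Mac\,Lane spectra, and is such a product itself.

In particular $E_{(2)}$ admits an $H\Z$-module structure, and
\[
S^{-V}\wedge E_{(2)}\simeq(S^{-V}\wedge H\Z)\wedge_{H\Z}E_{(2)}.
\]
By the Thom isomorphism, the functor $V\mapsto S^{-V}\wedge H\Z$ from $B\Or$ to $H\Z$-modules is equivalent to $\det^*(S^{1-\epsilon}\wedge H\Z)$. The second assertion now follows from~\eqref{eq:crt}.
\end{proof}

\section{Proof of the index theorem}
\label{sec:index}

We now take $K=S^d$ and use the splitting to define an invariant of families. We test it on the following states, which are the parametrized form of the group cohomology states of~\cite{CGLW}.

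Triangulate $S^d$ with polynomially many simplices of small diameter, so that the closed hemispheres of $S^d\supset S^{d-1}\supset\dots\supset S^0$ are full subcomplexes. Order the vertices. Let $\{U_i\}$ be a finite open cover of $T$, with Lipschitz functions $\lambda_i\ge0$ supported in $U_i$ and satisfying $\sum\lambda_i^2=1$. Let $g$ be a \v Cech $(d+1)$-cocycle of locally Lipschitz $U(1)$-valued functions, with class $[g]\in H^{d+2}(T;\Z)$. Give each vertex orthonormal basis states $\ket i$ and set
\[
\Psi_g(t)=\sum_{\mathbf i}\prod_v\lambda_{\mathbf i(v)}(t)\prod_\Delta g_{j,\mathbf i(\Delta)}(t)^{\pm1}\,\ket{\mathbf i}.
\]
Here $\mathbf i$ runs over the labelings of the vertices, $\Delta$ runs over the $d$-simplices with signs given by the orientation, and $j$ is any index with $t\in U_j$. By the cocycle identity the choice of $j$ does not matter.

Commuting gates of small diameter can be grouped into a circuit of small range, so $\Psi_g$ is a family of invertible states. Any two choices of data with the same class are the ends of a choice of data over $T\times[0,1]$. Hence the homotopy class of $\Psi_g$ depends only on $[g]$.

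Let $\Zh$ denote the $2$-adic integers.

\begin{theorem}\label{thm:index}
For every $d$ there is a homomorphism
\[
\ind\colon[T,\cF(S^d)]\longrightarrow H^{d+2}(T;\Zh),
\]
natural in the finite complex $T$, such that $\ind\Psi_g$ is the image of $[g]$.
\end{theorem}

Theorem~\ref{thm:main} reduces the construction to the case $T=S^{d+2}$. There we use Kitaev's pump, for which we must first implement paths of states by circuits.

\subsection{From families to circuits}

\begin{lemma}\label{lem:newton}
Let $\Phi_t$ be a family of invertible states with range $r$ on $N$ qubits, where $t$ runs over any metric space. There is a $\delta>0$, with $1/\delta$ a fixed polynomial in $N$ and $L$, with the following property. If all $\Phi_t$ are within $\delta$ of $\ket0$, then $\Phi_t\approx W_t\ket0$ for a family of circuits of range $r(\log L)^{O(1)}$.
\end{lemma}

\begin{proof}
We use Newton's method. Write $\Phi\propto\ket0+v$ with $v\perp\ket0$. Let $\Pi$ project onto the basis vectors whose set of excited qubits is nonempty and has diameter at most $2r$. In an invertible state, qubits at distance greater than $2r$ are independent up to a negligible error. Each qubit is excited with probability at most $\|v\|^2$. Summing over pairs gives
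\[
\|(1-\Pi)v\|\le2N\|v\|^2+\text{negligible}.
\]

Divide $\R^D$ into cubes $q$ of side $2r$, and order the qubits. Sorting basis vectors by the cube that contains their first excited qubit gives $\Pi v=\sum_qv_q$, where $v_q$ has excitations only within distance $2r$ of $q$. On that region define the gate
\[
\exp\bigl(\ket0\bra{v_q}-\ket{v_q}\bra0\bigr).
\]
These gates, arranged in $4^D$ layers, form a circuit $u(v)$ of range $O(r)$. Define $F(v)\perp\ket0$ by
\[
u(v)(\ket0+v)\propto\ket0+F(v).
\]
Then $F(0)=0$ and $dF(0)=1-\Pi$. There are at most $N$ gates, so the second derivative of $F$ is $O(N^2)$ on a ball whose radius is of order $1/N$. Hence, on a ball of suitable inverse polynomial radius at most $1/L$, the map $F$ is $2$-Lipschitz, and for our states
\[
\|F(v)\|\le\|v\|^{3/2}+\text{negligible}.
\]

The state $u(v)\Phi$ is invertible with range $O(r)$ and the same error as $\Phi$, so we can repeat the step. After $\lceil\log\log L\rceil$ steps the state is negligibly close to $\ket0$, while the range and the Lipschitz constant have grown by a factor $(\log L)^{O(1)}$. Let $W_t$ be the inverse of the product of the circuits used.
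\end{proof}

\begin{lemma}\label{lem:inverse}
For every family $\psi_t$ of invertible states over a finite complex, $\psi_t\otimes\overline{\psi_t}\approx U_t\ket0$ for a family of circuits of small range.
\end{lemma}

\begin{proof}
We repeat the proof of Proposition~\ref{prop:purify}, choosing the gates in families. Put $\Omega_S(t)=P((\psi_t)_S)$. These unit vectors are Lipschitz in $t$ and are prepared by circuits of range $O(\ell)$, uniformly in $S$. Fix $S$ and $b\notin S$.

Cover the parameter space by polynomially many balls of sufficiently small inverse polynomial radius. On each ball, undo a circuit that prepares $\Omega_S$ at the center of the ball and apply Lemma~\ref{lem:newton}. We get a family $W_t$ of range $R=\ell(\log L)^{O(1)}$ that prepares $\Omega_S(t)$. By Lemmas~\ref{lem:counter} and~\ref{lem:lift}, both $W_t^*\Omega_S(t)$ and $W_t^*\Omega_{S\cup b}(t)$ are negligibly close to $\ket0$ at distance greater than $5\ell+R$ from $b$. Project them onto $\ket0$ there, obtaining vectors $\chi_t$ and $\chi'_t$. Then
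\[
\kappa_t=W_t\bigl(\ket{\chi'_t}\bra{\chi_t}\otimes1\bigr)W_t^*
\]
is a contraction supported within $5\ell+2R$ of $b$, and $\kappa_t\Omega_S(t)\approx\Omega_{S\cup b}(t)$.

These conditions on $\kappa_t$ are convex. So a partition of unity gives such a $\kappa_t$ for all $t$, with a polynomial Lipschitz constant. Since $\kappa_t$ is a contraction, also $\kappa_t^*\Omega_{S\cup b}(t)\approx\Omega_S(t)$. With one new qubit, the gate
\[
\exp\tfrac\pi2\bigl(\kappa_t\otimes\ket1\bra0-\kappa_t^*\otimes\ket0\bra1\bigr),
\]
followed by a flip of that qubit, therefore takes $\Omega_S(t)$ to $\Omega_{S\cup b}(t)$ up to a negligible error.

Finally, sort the centers into $(\log L)^{O(1)}$ classes within which these gates are disjoint, and add them to $S$ class by class. The total range is $\ell(\log L)^{O(1)}$, which is small.
\end{proof}

\begin{lemma}\label{lem:path}
For every family $\psi(t,s)$ of invertible states over $T\times[0,1]$ there is a family of circuits $c(t,s)$ of small range with $c(t,s)\psi(t,0)\approx\psi(t,s)$.
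\end{lemma}

\begin{proof}
Put $\psi_j=\psi(t,js/M)$ for $0\le j\le M$, with $M$ a large polynomial. Lemma~\ref{lem:inverse} gives families $U_j$ preparing $\psi_j\otimes\overline{\psi_j}$. Lemma~\ref{lem:newton}, applied to $U_j^*(\psi_{j+1}\otimes\overline{\psi_j})$, then gives families preparing $\psi_{j+1}\otimes\overline{\psi_j}$. Starting from $\psi_0$, prepare these $M$ pairs in parallel on new qubits. Then remove the pairs $\psi_j\otimes\overline{\psi_j}$ for $j<M$ in parallel, and swap $\psi_M$ into the original qubits.
\end{proof}

\subsection{The pump}

For a circuit $\gamma$ on $S^d$, let $\gamma_-$ be obtained by deleting all gates that are not supported in the closed lower hemisphere. This operation respects concatenation and inversion of circuits.

Suppose that $\gamma$ has small range $r$ and fixes the state $\ket0$ up to a negligible error. In the light cone of a qubit far from the equator, either all gates are kept or none is. So $\gamma_-\ket0$ is negligibly close to $\ket0$ outside an $O(r)$-neighborhood of the equator. Project onto $\ket0$ there, normalize, and move the remaining qubits to the equator. The result is a pure state $[\gamma]$ on $S^{d-1}$. It is resettable by Lemma~\ref{lem:reset}, since moving qubits by $O(r)$ adds $O(r)$ to the range. So it is invertible by Proposition~\ref{prop:purify}. A family of such circuits gives a family of states.

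Now let $\psi(t,s)$ be a family with $\psi(t,0)=\psi(t,1)=\ket0$. Choose $c$ as in Lemma~\ref{lem:path}, and define
\[
\partial\psi(t)=[\,c(t,1)c(t,0)^{-1}\,].
\]
If $c'$ is a second choice, then
\[
s\longmapsto[\,c'(t,1)\,c'(t,s)^{-1}c(t,s)\,c(t,0)^{-1}\,]
\]
is a homotopy between the two results. Applying the construction over $T\times[0,1]$ shows that it respects homotopies. It also respects stacking. So we have a natural homomorphism
\[
\partial\colon[T,\Omega\cF(S^d)]\longrightarrow[T,\cF(S^{d-1})],
\]
and in particular maps $\pi_{k+1}\cF(S^d)\to\pi_k\cF(S^{d-1})$.

On $S^0$, the marginal of an invertible state at one of the two points is negligibly close to a pure state. For a family over $S^2$, its top eigenspace is a line bundle for each large $L$. Take the limit of the Chern numbers in the compact group $\Zh$, along a fixed free ultrafilter. Composing with $\partial^d$ gives the \emph{pumped Chern number}
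\[
\mathrm{ch}\colon\pi_{d+2}\cF(S^d)\longrightarrow\Zh.
\]

\begin{lemma}\label{lem:generator}
If $[g]$ generates $H^{d+2}(S^{d+2};\Z)$, then $\mathrm{ch}(\Psi_g)=\pm1$.
\end{lemma}

\begin{proof}
For $d=0$ the line bundle is spanned over $U_j$ by $\sum_i\lambda_ig_{ji}^{\pm1}\ket i$, and has Chern class $\pm[g]$. For the induction step, let $g$ be a $d$-cocycle on $T$. We construct a cocycle $g'$ representing its suspension, up to sign, with $\partial\Psi_{g'}\simeq\Psi_g$.

Cover the unreduced suspension of $T$ by the sets $U_i\times(0,1)$ and by disjoint neighborhoods of the two cone points, with new indices $0$ and $\infty$. Extend $g$ to a cochain $\tilde g$ by the value $1$ on tuples containing $0$. Let $g'=\delta\tilde g$ on tuples without $\infty$, and $g'=1$ on tuples with $\infty$. Since $\delta g=1$, this is a cocycle, and by Mayer--Vietoris it represents the suspension of $\pm[g]$.

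Let $\ket\lambda=\sum_i\lambda_i(t)\ket i$, and let $Z(t)$ multiply $\ket{\mathbf i}$ by $\prod_\Delta\tilde g_{\mathbf i(\Delta)}(t)^{\pm1}$. Each factor is needed only on the common support of the relevant $\lambda_i$. To make $Z$ a family of circuits, give each simplex an extra qubit and extend $\operatorname{diag}(\tilde g,\tilde g^{-1})$ to a Lipschitz map $T\to SU(2)$. This is possible because the diagonal circle bounds a disk. We group the gates separately in the two hemispheres.

Along the suspension coordinate $s$, the family $\Psi_{g'}$ is $c(t,s)\ket0$ with
\[
c(t,s)=O_2(t,s)Z(t)O_1(t,s).
\]
Here $O_1$ rotates each vertex from $\ket0$ to $\ket\lambda$ during the first half of the interval. In the second half $O_2$ rotates each vertex from $\ket\lambda$ to $\ket\infty$, and we close the loop by letting it continue to $\ket0$. In this description we use that $g=\delta(g_{j,\,\cdot})$ over $U_j$, so that $Z$ fixes $\bigotimes_v\ket\lambda$ on the closed manifold $S^d$.

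By the same identity, $Z_-$ acts on $\bigotimes_v\ket\lambda$ over the lower hemisphere by the boundary term, which is the phase defining $\Psi_g$ on the equator. Since $Z_-$ fixes $\ket0$, it follows that $\partial\Psi_{g'}=O_2(t,1)\Psi_g(t)$. This is homotopic to $\Psi_g$ through $O_2(t,s)\Psi_g(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
The homomorphism $\mathrm{ch}$ factors through $\pi_{d+2}E_{(2)}$. By Theorem~\ref{thm:main} it is induced by a map of spectra
\[
E(S^d)\longrightarrow\Sigma^{d+2}H\Zh,
\]
and this map defines $\ind$. The assignment $[g]\mapsto\ind\Psi_g$ is a natural transformation from $H^{d+2}(-;\Z)$ to $H^{d+2}(-;\Zh)$ on finite complexes. Evaluating it on finite skeleta of $K(\Z,d+2)$ shows that it is multiplication by a constant. By Lemma~\ref{lem:generator} the constant is $\pm1$, and we choose the sign of $\ind$ accordingly.
\end{proof}

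\section{Consequences and outlook}

Theorem~\ref{thm:main} says that invertible spin systems contain no $2$-primary higher fermions. Every element of $\pi_k(\Sph)$ of $2$-power order acts by zero on $\pi_*E$. For example, the loop that exchanges two copies of an invertible state is contractible. Likewise, if a map $E\to\Sigma^{d+2}I\Z$ is used to attach a framed invertible field theory to each phase, then all of these theories have odd order. In~\cite{KMS} the absence of higher fermions follows from the choice of tangential structure on spacetime. Here it follows from the fact that the local degrees of freedom are qubits.

The splitting also gives a natural isomorphism
\[
[T,\cF(K)]_{(2)}\cong\prod_{k\ge0}H^k\bigl(T;\pi_kE_{(2)}\bigr)
\]
for finite $T$. So the Atiyah--Hirzebruch spectral sequence, which physically describes decorated domain walls, has neither differentials nor extension problems at the prime $2$. The class $\ind$ is a $2$-adic counterpart of the higher Berry class of~\cite{KS}, and it has no denominators in any dimension.

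We turn to symmetry-protected phases. Let $\Gamma$ be a finite group. A \emph{$\Gamma$-state} is an invertible state on $S^d$ that is invariant under an on-site unitary action of $\Gamma$. Two $\Gamma$-states are \emph{in the same phase} if they are joined by a family of $\Gamma$-states, possibly after equivariant on-site isometries. Such isometries include adding ancillas with an invariant vector. States related by a circuit of small range with $\Gamma$-invariant gates are in the same phase. For a homogeneous cocycle $\nu\colon\Gamma^{d+2}\to U(1)$, the state of~\cite{CGLW} has $\C[\Gamma]$ at each vertex and is proportional to
\[
\sum_{\boldsymbol\gamma}\prod_\Delta\nu\bigl(1,\boldsymbol\gamma(\Delta)\bigr)^{\pm1}\ket{\boldsymbol\gamma}.
\]

\begin{corollary}\label{cor:spt}
For every $d$ and every finite group $\Gamma$ there is an invariant of phases of $\Gamma$-states, additive under stacking, with values in the $2$-primary part of $H^{d+1}(\Gamma;U(1))$. On the group cohomology state of $\nu$ it is the $2$-primary part of $[\nu]$. In particular, for a $2$-group, different cohomology classes give different phases.
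\end{corollary}

\begin{proof}
Let $T$ be a finite $(d+3)$-skeleton of $B\Gamma$. Then $H^{d+2}(T;\Zh)$ is the $2$-primary part of $H^{d+2}(\Gamma;\Z)\cong H^{d+1}(\Gamma;U(1))$. Choose a cover of $T$ that trivializes the universal bundle, with transition functions $\gamma_{ij}$ and functions $\lambda_i$ as above. For $t\in U_j$, apply at each site the isometry
\[
v\longmapsto\sum_i\lambda_i(t)\,\ket i\otimes\gamma_{ij}(t)v.
\]
On a $\Gamma$-state the result is independent of $j$, and so is a family over $T$. Its homotopy class depends only on the phase and is additive. Apply $\ind$ to it.

For the state of $\nu$, this family is $\Psi_g$ for the cover indexed by pairs $(i,\gamma)$, with functions $\lambda_i/\sqrt{|\Gamma|}$ and
\[
g_{(i_0,\gamma_0),\dots,(i_{d+1},\gamma_{d+1})}=\nu(\gamma_{ji_0}\gamma_0,\dots,\gamma_{ji_{d+1}}\gamma_{d+1}).
\]
This cocycle represents $[\nu]$, so Theorem~\ref{thm:index} applies.
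\end{proof}

Some limitations should be stated. The index depends on a choice of splitting and of an ultrafilter, made once for each $d$, although its values on the states above do not. We have not compared the homotopy type of $\cF(K)$ with the infinite-volume models of~\cite{Kubota,JST}. We also do not compute the groups $\pi_*E$. Theorem~\ref{thm:main} shows that at the prime $2$ they are all that remains to be found.

At odd primes $I_\Z MSO$ has nonzero $k$-invariants, so one expects neither the splitting nor the injectivity in Corollary~\ref{cor:spt} to persist; see~\cite{STZ} for the relation to Steenrod's problem. We do expect the second part of Theorem~\ref{thm:main} to hold without localization. Our argument uses only commuting reflections, and so cannot see odd torsion. A natural next step is to find a version of canonical purification with dihedral symmetry, extending the rotation invariant states of~\cite{SopenkoRP} beyond two dimensions.

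For lattice fermions, the exchange of the two copies in~\eqref{eq:sym} carries Koszul signs. We expect that the analog of Proposition~\ref{prop:klein} then identifies the exchange of two layers with a pump of fermion parity, in agreement with the spin-statistics connection for theories on spin manifolds.

\end{document}
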